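# A short proof of strong Banach property (T) for higher rank simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Laat and de la Salle proved that every connected simple Lie group of real rank at least 2 has strong property (T) with respect to a class $\mathcal E_{10}$ of Banach spaces. We give a short, self-contained proof that treats all these groups at once, including those with infinite centre. It uses one commutation identity and one elementary estimate for averages along lines in the plane. It applies to every Banach space of nontrivial type.

## 1. Introduction

A *length function* on a locally compact group $G$ is a continuous map $\ell:G\to[0,\infty)$ with $\ell(g^{-1})=\ell(g)$ and $\ell(gh)\le\ell(g)+\ell(h)$. We use the formulation of Lafforgue's property given in [LS15].

**Definition.** The group $G$ has *strong property (T)* with respect to a class $\mathcal E$ of Banach spaces if, for every length function $\ell$, there are compactly supported symmetric Borel measures $m_n$ on $G$ with the following property. For each $E\in\mathcal E$ there is $t>0$ such that, for every strongly continuous representation $\pi$ of $G$ on $E$ satisfying
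$$\|\pi(g)\|\le Le^{t\ell(g)}\qquad(g\in G)\tag{1}$$
for some $L$, the operators $\pi(m_n)$ converge in norm to a projection onto the space $E^G$ of invariant vectors.

For $r>2$, let $\mathcal E_r$ be the smallest class that contains the spaces of type $p$ and cotype $q$ with $1/p-1/q<1/r$ and is closed under the following operations: subspaces, quotients, ultrapowers, and complex interpolation $[E_0,E_1]_\theta$, where $0<\theta<1$, $E_0$ is arbitrary and $E_1$ is isomorphic to a member of the class.

### Known results

Lafforgue [La08] proved strong property (T) for $\mathrm{SL}(3,\mathbb R)$ and Hilbert spaces, and de la Salle [S16] extended this to $\mathcal E_4$. De Laat and de la Salle [LS15, Theorem A] proved it for all connected simple Lie groups of real rank at least 2 and the class $\mathcal E_{10}$. Weaker hypotheses on the space suffice in large rank [LMS], and the method was extended to non-uniform lattices in [S19].

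Over non-Archimedean fields, nontrivial type suffices, by Lafforgue [La09] and Liao [Li]. Lafforgue [La09] asked whether the same holds over $\mathbb R$. Yao [Y] recently proved this for $\mathrm{SL}(3,\mathbb R)$ and its lattices. For isometric actions on uniformly convex spaces, Oppenheim [O] and de Laat and de la Salle [LS23] obtained spectral gap and fixed point theorems by working with nilpotent subgroups.

To my knowledge, all existing proofs of [LS15, Theorem A] follow one scheme. They reduce to three groups: $\mathrm{SL}(3,\mathbb R)$, $\mathrm{Sp}(2,\mathbb R)$ and the universal cover of the latter. For these they use Schatten norm estimates coming from Legendre and Jacobi polynomials, explicit $KAK$ decompositions, and zigzag paths in the Weyl chamber. Nontrivial $K$-types need a separate argument, and the universal cover needs a quasi-morphism.

### What is new

The proof below uses none of these ingredients and has no case distinctions. Besides basic Fourier analysis and calculus with smooth vectors, it uses only the textbook facts on restricted roots recalled in Section 3.

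For a Banach space $E$ and an integer $k\ge1$, let $B_k(E)\le1$ be the least constant such that
$$\mathbb E\Big\|\sum_{j=1}^k\varepsilon_jw_j\Big\|^2\le B_k(E)^2\,k\sum_{j=1}^k\|w_j\|^2\qquad(w_1,\dots,w_k\in E),\tag{2}$$
where the $\varepsilon_j$ are independent uniform signs.

**Theorem.** *Let $G$ be a connected Lie group whose Lie algebra is simple of real rank at least 2. There are compactly supported symmetric probability measures $m_n$ on $G$ with the following property. For every length function $\ell$ and every $k$ there are $t,c>0$ such that, if $B_k(E)\le\frac12$ and $\pi$ is a strongly continuous representation on $E$ satisfying (1), then*
$$\|\pi(m_n)-P\|\le Ce^{-cn}$$
*for some projection $P$ onto $E^G$. The constant $C$ depends only on $G,\ell,k,L$.*

**Corollary.** *Such a group has strong property (T) with respect to the class of all Banach spaces of nontrivial type, and with respect to every $\mathcal E_r$, $r>2$. In particular, [LS15, Theorem A] holds.*

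*Proof.* It suffices to check that $B_k(E)\to0$ for these spaces. If $E$ has Rademacher type $p>1$, Hölder's inequality gives $B_k(E)=O(k^{1/p-1})$. Gaussian type, which is used in [LS15], implies Rademacher type by Jensen's inequality.

The nonzero spaces generating $\mathcal E_r$ have $q\ge2$, hence $p>1$. Passing to a subspace, quotient or ultrapower does not increase $B_k$, and an isomorphism changes it by a factor bounded independently of $k$. Finally, interpolating (2) gives $B_k([E_0,E_1]_\theta)\le B_k(E_1)^\theta$. ∎

So the simpler proof also gives a stronger result, which answers Lafforgue's question for all higher rank simple Lie groups. As far as I know, this is new already for $\mathrm{Sp}(2,\mathbb R)$.

### The idea and its sources

Let $f$ be a smooth bump function on $G$, and let $a_r$ go to infinity along a regular direction in a maximal split torus. As in Mautner's lemma, the vector $\zeta_r=\pi(a_r)\pi(f)\xi$ is almost invariant under the positive root groups. We show that, after one more smoothing, it is also almost invariant under the negative simple root groups. Together these groups generate $G$.

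The mechanism is visible in $\mathrm{SL}(3,\mathbb R)$, where
$$(1-xE_{23})\big(1+yE_{31}+(h+xy)E_{21}\big)=(1+yE_{31}+hE_{21})(1-xE_{23}).$$
The last factor almost fixes $\zeta_r$. Put $u(y,s)=\pi(1+yE_{31}+sE_{21})\zeta_r$. The identity says that the average of $u$ on the horizontal line $s=h$ is almost the image, under $\pi(1-xE_{23})$, of its average on the line $s=h+xy$. We may choose the slope $x$ freely. For a suitable slope, averages on nearby parallel lines are close (Proposition 3). Hence the horizontal averages hardly depend on $h$.

Averages over lines appear in Lafforgue's non-Archimedean proofs [La08, La09]. The use of nilpotent subgroups in the real case follows [O, LS23]. An estimate of essentially the same form as Lemma 2, including the restriction to narrow frequency bands, is due to Yao [Y, §3]. It is proved there with Bourgain's Hausdorff–Young theorem and a finite Fourier factorisation. Our proof needs neither. It combines the classical fact that lacunary exponentials imitate random signs with an induction on scales of the kind used in decoupling theory [BD].

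## 2. Averages along lines

Fix a nonzero Banach space $E$ with $B_k(E)\le\frac12$. Taking a single nonzero $w_j$ in (2) shows that $k\ge4$. Constants in this section depend only on $k$.

We take $E$ complex. The conclusion of this section, Proposition 3, then follows for real $E$ too: the complexification with norm $\|v+iw\|^2=\frac1\pi\int_0^{2\pi}\|v\cos\theta-w\sin\theta\|^2d\theta$ contains $E$ isometrically and has the same $B_k$.

Write $\|\cdot\|_2$ for the norm of $L^2(\mathbb R;E)$ or $L^2(\mathbb R^2;E)$. The *spectrum* of a Schwartz function $F:\mathbb R\to E$ is the support of $\widehat F(\omega)=\int e^{-i\omega x}F(x)\,dx$. If the spectrum lies in $[\omega-\sigma,\omega+\sigma]$, we have Bernstein's inequality
$$\|F(\cdot+h)-e^{i\omega h}F\|_2\le C_0\,\sigma|h|\,\|F\|_2,\tag{3}$$
with $C_0$ absolute. Indeed, by modulation and dilation we may assume $\omega=0$ and $\sigma=1$. Then $F=\kappa*F$ for a fixed scalar Schwartz function $\kappa$ with $\widehat\kappa=1$ on $[-1,1]$, and $\|\kappa(\cdot+h)-\kappa\|_1\le|h|\,\|\kappa'\|_1$.

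The geometry of $E$ is used only in the following small improvement of the triangle inequality.

**Lemma 1.** *There is an integer $K\ge3$ with the following property. Let $R>0$, and let $F_0,\dots,F_{K-1}:\mathbb R^2\to E$ be Schwartz functions such that $F_j(\cdot,s)$ has spectrum in $[(j-3)R,(j+3)R]$ for every $s$. Then*
$$\Big\|\sum_{j=0}^{K-1}F_j\Big\|_2\le(K-1)\max_j\|F_j\|_2.$$

*Proof.* By scaling, assume $R=1$ and $\max_j\|F_j\|_2=1$. Fix an even integer $M\ge8\pi(3C_0+1)$ and put $K=M^k+1$. Integrating (2) over $\mathbb R^2$, we find signs $\varepsilon_l=(-1)^{b_l}$, with $b_l\in\{0,1\}$, such that
$$\Big\|\sum_{l=1}^k\varepsilon_lF_{M^l}\Big\|_2\le\frac k2.$$

We now produce these signs by a translation. Put $h=\pi\sum_{l=1}^kb_lM^{-l}$, so that $0\le h\le2\pi/M$. Since $M$ is even, $M^lh$ is within $2\pi/M$ of $\pi b_l+2\pi\mathbb Z$. Thus $|e^{iM^lh}-\varepsilon_l|\le2\pi/M$. By (3) in the first variable,
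$$\|F_{M^l}(\cdot+h,\cdot)-\varepsilon_lF_{M^l}\|_2\le(3C_0+1)\frac{2\pi}M\le\frac14.$$
Translations preserve the norm, so
$$\Big\|\sum_{l=1}^kF_{M^l}\Big\|_2\le\frac k2+\frac k4\le k-1.$$
Each of the other $K-k$ functions has norm at most 1. ∎

Define $\vartheta\in(0,1)$ by $K^{-\vartheta}=1-1/K$. Fix an even scalar Schwartz function $\chi$ with spectrum in $[-1,1]$ and $\chi\ge1$ on $[0,1]$. For example, let $\widehat\chi$ be a large multiple of an even nonnegative bump function.

For a continuous map $y\mapsto v_y$ from $[0,1]$ to the Schwartz space $\mathcal S(\mathbb R;E)$, and an interval $I\subset[0,1]$, put
$$\mathcal R_Iv(x,s)=\chi(x)\int_Iv_y(s+xy)\,dy,\qquad \mathcal R=\mathcal R_{[0,1]},\qquad \|v\|_*=\sup_y\|v_y\|_2.$$
Then $\mathcal R_Iv$ is a Schwartz function on $\mathbb R^2$, and Minkowski's inequality gives
$$\|\mathcal R_Iv\|_2\le\|\chi\|_2\,|I|\,\|v\|_*.\tag{4}$$

**Lemma 2.** *Let $\lambda\ge1$ and $J=[\lambda,(1+1/K)\lambda]$. If all $v_y$ have spectrum in $J$, or all have spectrum in $-J$, then*
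$$\|\mathcal Rv\|_2\le2\|\chi\|_2\,\lambda^{-\vartheta}\|v\|_*.$$

*Proof.* Since $\chi$ is even, the reflection $(x,s)\mapsto(-x,-s)$ reduces the second case to the first.

Let $I=[y_0,y_0+Kw]\subset[0,1]$, and suppose that $R:=\lambda w\ge1$. Cut $I$ into the intervals $I_j=[y_0+jw,\,y_0+(j+1)w]$, $0\le j<K$, and set
$$F_j(x,s)=\mathcal R_{I_j}v(x,s-xy_0)=\chi(x)\int_{I_j}v_y\big(s+x(y-y_0)\big)\,dy.$$
By Fourier inversion, $F_j(\cdot,s)$ is a superposition of the functions $\chi(x)e^{i\omega(y-y_0)x}$ with $\omega\in J$ and $y\in I_j$. For such $\omega$ and $y$,
$$jR\le\omega(y-y_0)\le(j+1)(1+1/K)R\le(j+2)R.$$
As $\chi$ has spectrum in $[-R,R]$, Lemma 1 applies. The shear $(x,s)\mapsto(x,s-xy_0)$ preserves Lebesgue measure, so
$$\|\mathcal R_Iv\|_2\le(K-1)\max_j\|\mathcal R_{I_j}v\|_2.$$

Starting from $[0,1]$, apply this $n=\lfloor\log_K\lambda\rfloor$ times, and then use (4) on intervals of length $K^{-n}$. This gives
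$$\|\mathcal Rv\|_2\le(1-1/K)^n\|\chi\|_2\|v\|_*.$$
Finally, $(1-1/K)^n=K^{-n\vartheta}\le K^\vartheta\lambda^{-\vartheta}\le2\lambda^{-\vartheta}$. ∎

**Proposition 3.** *For every smooth $u:\mathbb R^2\to E$ and every $h\in(0,1]$, there are $x,s\in[0,1]$ such that*
$$\Big\|\int_0^1\big(u(y,s+xy+h)-u(y,s+xy)\big)\,dy\Big\|\le Ch^\vartheta\sup_{[0,1]\times[-1,4]}\|u\|.$$

*Proof.* Normalise the supremum to be at most 1. Multiply $u$ by a smooth cutoff in the second variable that equals 1 on $[0,3]$ and is supported in $[-1,4]$. This leaves the integral unchanged, and now $\|u(y,\cdot)\|_2\le\sqrt5$ for $y\in[0,1]$.

Put $v_y(s)=u(y,s+h)-u(y,s)$. Since $\chi\ge1$ on $[0,1]$, it suffices to prove $\|\mathcal Rv\|_2\le Ch^\vartheta$. For any scalar Schwartz function $\psi$, convolution in $s$ satisfies
$$\|\psi*v\|_*\le\sqrt5\,\|\psi(\cdot+h)-\psi\|_1\le\sqrt5\,\min\big(2\|\psi\|_1,\ h\|\psi'\|_1\big).\tag{5}$$

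Let $\rho=(1+1/K)^{1/2}$. Choose a Schwartz function $\phi$ with $\widehat\phi=1$ on $[-1,1]$ and spectrum in $[-\rho,\rho]$. Write
$$\widehat\phi(\omega/\rho)-\widehat\phi(\omega)=\widehat{\psi^+}(\omega)+\widehat{\psi^-}(\omega),$$
where $\psi^\pm$ is Schwartz with spectrum in $\pm[1,\rho^2]$. Set $\psi_j^\pm(s)=\rho^j\psi^\pm(\rho^js)$. Then
$$v=\phi*v+\sum_{j\ge0}\big(\psi_j^+*v+\psi_j^-*v\big).$$
The series converges in $\|\cdot\|_*$, because its partial sums are convolutions of the smooth, compactly supported function $v$ with an approximate identity.

Apply (4) to the first term and Lemma 2, with $\lambda=\rho^j$, to the others. By (5),
$$\|\mathcal Rv\|_2\le C_1h+C_1\sum_{j\ge0}\rho^{-j\vartheta}\min(1,\rho^jh)\le Ch^\vartheta.$$
For the last step, split the sum at $\rho^j=1/h$ and use $0<\vartheta<1$. ∎

## 3. A lemma on roots

Let $\mathfrak g$ be the Lie algebra of $G$. We recall some standard facts; see [K, §§II.5, VI.4–5]. There is a restricted root decomposition
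$$\mathfrak g=\mathfrak g_0\oplus\bigoplus_{\lambda\in\Sigma}\mathfrak g_\lambda,\qquad[\mathfrak g_\lambda,\mathfrak g_\mu]\subset\mathfrak g_{\lambda+\mu},$$
with respect to a maximal split abelian subalgebra $\mathfrak a$. The set $\Sigma\subset\mathfrak a^*$ is an irreducible, possibly non-reduced, root system of rank $\dim\mathfrak a\ge2$. We call the elements of the spaces $\mathfrak g_\lambda$, $\lambda\in\Sigma$, *root vectors*. Fix a set of simple roots, and let $\mathfrak n$ be the sum of the positive root spaces.

Each nonzero $Y\in\mathfrak g_\mu$, $\mu\in\Sigma$, is the raising element of an $\mathfrak{sl}_2$-triple whose semisimple element acts on $\mathfrak g_\lambda$ by $2\langle\lambda,\mu\rangle/\langle\mu,\mu\rangle$. In a finite-dimensional $\mathfrak{sl}_2$-module, every vector of positive weight is in the image of the raising element. Hence
$$\mathfrak g_\lambda=[Y,\mathfrak g_{\lambda-\mu}]\qquad\text{if }\ 0\ne Y\in\mathfrak g_\mu\ \text{ and }\ \langle\lambda,\mu\rangle>0.\tag{6}$$

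**Lemma 4.**

*(a) The Lie algebra $\mathfrak g$ is generated by $\mathfrak n$ and the spaces $\mathfrak g_{-\gamma}$ with $\gamma$ simple.*

*(b) If $\gamma$ is simple and $0\neq Z\in\mathfrak g_{-\gamma}$, there are root vectors $X,Y$ such that*
$$[Y,X]=Z,\qquad[Y,Z]=0,\qquad(\operatorname{ad}Z)^jX\in\mathfrak n\quad\text{for all }j\ge0.\tag{7}$$

*Proof.* (a) If $\lambda$ is a positive root that is not simple, choose a simple root $\gamma$ with $\langle\lambda,\gamma\rangle>0$. By (6), $\mathfrak g_{-\lambda}=[\mathfrak g_{-\gamma},\mathfrak g_{-(\lambda-\gamma)}]$. By induction on the height of $\lambda$, we obtain all root spaces. The subalgebra they generate is normalised by $\mathfrak g_0$. It is therefore a nonzero ideal, hence all of $\mathfrak g$.

(b) Since $\Sigma$ is irreducible of rank at least 2, there is a simple root $\alpha$ with $\langle\alpha,\gamma\rangle<0$. This is the only use of higher rank. Let $s_\gamma$ be the reflection in $\gamma$, and put $\beta=s_\gamma\alpha\in\alpha+\mathbb Z\gamma$. Take any nonzero $Y\in\mathfrak g_{-\beta}$.

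The difference of two distinct simple roots is neither a root nor zero. The same is then true of $\beta+\gamma=s_\gamma(\alpha-\gamma)$, so $[Y,Z]=0$.

Next, $\langle\beta,\gamma\rangle=-\langle\alpha,\gamma\rangle>0$. So (6) gives $X\in\mathfrak g_{\beta-\gamma}$ with $[Y,X]=Z$.

Finally, $(\operatorname{ad}Z)^jX$ has weight $\beta-(j+1)\gamma$, in which $\alpha$ has coefficient 1. It is therefore zero or lies in a positive root space. ∎

Write $e^V$ for $\exp V\in G$. For any triple satisfying (7) and any $y,h\in\mathbb R$, consider the curve
$$g(x)=e^{xX}\,e^{yY+(h+xy)Z}.$$
Its left logarithmic derivative is
$$g(x)^{-1}g'(x)=e^{-(h+xy)\operatorname{ad}Z}e^{-y\operatorname{ad}Y}X+yZ=e^{-(h+xy)\operatorname{ad}Z}X\ \in\ \mathfrak n,\tag{8}$$
because $Y$ commutes with $Z$ and $e^{-y\operatorname{ad}Y}X=X-yZ$. This is the general form of the matrix identity in the introduction.

## 4. Proof of the Theorem

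### The measures and the constants

Fix $H\in\mathfrak a$ with $\lambda(H)\ge1$ for all positive roots $\lambda$, and put $a_r=e^{rH}$. The group $G$ is unimodular. Fix a probability density $f\in C_c^\infty(G)$ with $f(g^{-1})=f(g)$, and define
$$m_n=f*\tfrac12(\delta_{a_n}+\delta_{a_{-n}})*f.$$
These are compactly supported symmetric probability measures. With $\vartheta$ from Section 2, put
$$d=\dim\mathfrak g,\qquad c=\frac{\vartheta}{10(d+2)},\qquad A=1+\max_{|r|\le1}\ell(a_r),\qquad t=\frac c{2A}.$$

Let $\pi$ satisfy (1), let $\xi\in E$ be a unit vector, and set
$$\zeta_r=\pi(a_r)\pi(f)\xi\qquad(r\ge0).$$
Below, the constants implied by $\lesssim$ may depend on $G,\ell,k,L$ and on the test functions and Lie algebra elements that have been fixed. They never depend on $r$, $\xi$, $E$ or $\pi$.

### Three routine facts

*Growth.* By subadditivity, $\ell(a_{\pm r})\le A(1+r)$. If $V$ is a fixed root vector and $|\tau|\le4e^r$, then $e^{\tau V}=a_{\pm r}e^{\tau'V}a_{\mp r}$ for a suitable sign and some $|\tau'|\le4$. Hence
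$$\|\pi(a_r)\|\lesssim e^{cr},\qquad\|\pi(e^{\tau V})\|\lesssim e^{cr}\quad(|\tau|\le4e^r).\tag{9}$$

*Smoothing.* A vector $\zeta$ is *smooth* if $g\mapsto\pi(g)\zeta$ is smooth. The smooth vectors are stable under $G$, and $\mathfrak g$ acts on them by $V\zeta=\frac d{d\tau}\big|_{\tau=0}\pi(e^{\tau V})\zeta$. For $\varphi\in C_c^\infty(G)$, the range of $\pi(\varphi)$ consists of smooth vectors. In particular $\zeta_r$ is smooth. Differentiating the left and right translates of $\varphi$ gives
$$V\pi(\varphi)=\pi({}_V\varphi),\qquad\pi(\varphi)V=\pi(\varphi_V),\tag{10}$$
the second identity holding on smooth vectors. Here ${}_V\varphi,\varphi_V\in C_c^\infty(G)$ depend linearly on $V$ and do not depend on $\pi$.

*Almost invariance under $\mathfrak n$.* Fix a norm $|\cdot|$ on $\mathfrak g$. We have $V\zeta_r=\pi(a_r)\big(\operatorname{Ad}(a_{-r})V\big)\pi(f)\xi$, and $|\operatorname{Ad}(a_{-r})V|\lesssim e^{-r}|V|$ on $\mathfrak n$. So (9) and (10) give
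$$\|\zeta_r\|\lesssim e^{cr},\qquad\|V\zeta_r\|\lesssim e^{cr}e^{-r}|V|\quad\text{uniformly in }V\in\mathfrak n.\tag{11}$$

### The main estimate

**Proposition 5.** *For every $V\in\mathfrak g$ and every $\varphi\in C_c^\infty(G)$,*
$$\|\pi(\varphi)V\zeta_r\|\lesssim e^{-cr}.$$

*Proof.* The elements $V$ for which this holds for all $\varphi$ form a Lie subalgebra, because (10) gives
$$\pi(\varphi)[V,W]\zeta_r=\pi(\varphi_V)W\zeta_r-\pi(\varphi_W)V\zeta_r.$$
This subalgebra contains $\mathfrak n$, by (11) and $c\le\frac12$. By Lemma 4(a), it remains to treat a nonzero $Z\in\mathfrak g_{-\gamma}$ with $\gamma$ simple.

Take $X,Y$ from Lemma 4(b) and rescale:
$$N=e^{r/(d+2)},\qquad X_N=N^2X,\qquad Y_N=N^{-1}Y,\qquad Z_N=NZ.$$
The triple $X_N,Y_N,Z_N$ still satisfies (7). Define the smooth function
$$u(y,s)=\pi(e^{yY_N+sZ_N})\zeta_r=\pi(e^{yY_N})\pi(e^{sZ_N})\zeta_r.$$
Let $x,y\in[0,1]$ and $|s|\le4$. Since $1\le N\le N^2\le e^r$, we get from (1), (9) and (11) that
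$$\|\pi(e^{yY_N})\|\lesssim1,\qquad\|\pi(e^{xX_N})\|,\ \|\pi(e^{sZ_N})\|\lesssim e^{cr},\qquad\|u(y,s)\|\lesssim e^{2cr}.\tag{12}$$

**Step 1: changing the slope.** Let $x,y,h\in[0,1]$. By (8),
$$\frac{\partial}{\partial x}\Big[\pi(e^{xX_N})\,u(y,h+xy)\Big]=\pi\big(e^{xX_N}e^{yY_N+(h+xy)Z_N}\big)\,W\zeta_r,$$
where $W=e^{-(h+xy)\operatorname{ad}Z_N}X_N\in\mathfrak n$. As $(\operatorname{ad}Z)^d=0$, we have $|W|\lesssim N^{d+1}=e^r/N$. By (11) and (12), the derivative has norm $\lesssim e^{3cr}/N$. Integrating from $0$ to $x$ gives, uniformly in $x,y,h\in[0,1]$,
$$\big\|\pi(e^{xX_N})\,u(y,h+xy)-u(y,h)\big\|\lesssim e^{3cr}N^{-1}.\tag{13}$$

**Step 2: comparing parallel lines.** Let $0<h\le1/N$. Proposition 3 and (12) give $x,s\in[0,1]$ with
$$\Big\|\int_0^1\big(u(y,s+xy+h)-u(y,s+xy)\big)\,dy\Big\|\lesssim e^{2cr}N^{-\vartheta}.$$
Apply to this integral the operator $\pi(e^{xX_N})\pi(e^{-sZ_N})$, which has norm $\lesssim e^{2cr}$. The integrand becomes $\pi(e^{xX_N})\big(u(y,h+xy)-u(y,xy)\big)$. Using (13) for $h$ and for $0$, we obtain
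$$\Big\|\int_0^1\big(u(y,h)-u(y,0)\big)\,dy\Big\|\lesssim e^{4cr}N^{-\vartheta}.\tag{14}$$

**Step 3: removing the average.** By (10),
$$\partial_y\,\pi(\varphi)u(y,s)=N^{-1}\pi(\varphi_Y)u(y,s).$$
Hence $\|\pi(\varphi)(u(y,s)-u(0,s))\|\lesssim e^{2cr}/N$ for $y,s\in[0,1]$. Put
$$\Phi(\tau)=\pi(\varphi)\pi(e^{\tau Z})\zeta_r=\pi(\varphi)\,u(0,\tau/N).$$
Applying $\pi(\varphi)$ to the integral in (14), with $h=\tau/N$, gives
$$\|\Phi(\tau)-\Phi(0)\|\lesssim e^{4cr}N^{-\vartheta}\qquad\text{uniformly in }\tau\in(0,1].$$
Also $\Phi''(\tau)=\pi\big((\varphi_Z)_Z\big)\pi(e^{\tau Z})\zeta_r$ has norm $\lesssim e^{cr}$ on $[0,1]$. Taylor's formula with $\tau=N^{-\vartheta/2}=e^{-5cr}$ now yields
$$\|\pi(\varphi)Z\zeta_r\|=\|\Phi'(0)\|\le\frac{\|\Phi(\tau)-\Phi(0)\|}{\tau}+\tau\sup_{[0,1]}\|\Phi''\|\lesssim e^{4cr}e^{-5cr}=e^{-cr}.\qquad∎$$

### Conclusion

Put $P_r=\pi(f)\pi(a_r)\pi(f)$. By Proposition 5,
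$$\Big\|\frac d{dr}P_r\xi\Big\|=\|\pi(f)H\zeta_r\|\lesssim e^{-cr},$$
uniformly over unit vectors $\xi$. So $P_r$ converges in operator norm, as $r\to+\infty$, to an operator $P^+$, and $\|P_r-P^+\|\lesssim e^{-cr}$.

We check that $P^+$ takes values in $E^G$. Let $V\in\mathfrak g$. Write $\operatorname{Ad}(g^{-1})V=\sum_ip_i(g)V_i$, where $(V_i)$ is a basis of $\mathfrak g$ and the $p_i$ are smooth. By Proposition 5 again,
$$VP_r\xi=\int_Gf(g)\,\pi(g)\big(\operatorname{Ad}(g^{-1})V\big)\zeta_r\,dg=\sum_i\pi(p_if)V_i\zeta_r\longrightarrow0.$$
Therefore
$$(\pi(e^V)-1)P^+\xi=\lim_{r\to\infty}\int_0^1\pi(e^{\tau V})VP_r\xi\,d\tau=0.$$
As $G$ is connected, $P^+\xi\in E^G$. Each $P_r$ is the identity on $E^G$, and hence so is $P^+$.

Now replace $H$ by $-H$ and the positive roots by the negative ones. This changes neither $c$ nor $t$. The same argument shows that $P_{-r}$ converges at the same rate to an operator $P^-$ with values in $E^G$ that is the identity on $E^G$.

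The average $P=\frac12(P^++P^-)$ also has these two properties, so it is a projection onto $E^G$. Since $\pi(m_n)=\frac12(P_n+P_{-n})$, we conclude that $\|\pi(m_n)-P\|\lesssim e^{-cn}$. This proves the Theorem. ∎
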